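\documentclass[11pt, a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\numberwithin{equation}{section}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem*{claim}{Claim}

\DeclareMathOperator{\h}{H}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\vcd}{vcd}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\PMod}{PMod}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Min}{Min}
\DeclareMathOperator{\Ext}{Ext}
\newcommand{\I}{\mathcal{I}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bd}{\partial}
\newcommand{\sub}{\subseteq}

\begin{document}

\title{The dimension of the partial Torelli groups}
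\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed oriented surface of genus $g\ge 2$, and let $V$ be a rational subspace of its first homology on which the intersection form has rank~$2k$. We prove that the mapping classes fixing~$V$ pointwise form a group of virtual cohomological dimension $4g-5-k$. This confirms a conjecture of Bestvina, Bux and Margalit, which interpolates between Harer's formula for the mapping class group and their own for the Torelli group.

The proof decomposes oriented surgeries to attach a weighted multicurve to each hyperbolic metric, and then discards the curves that are homologically orthogonal to~$V$. The same construction shows that, for $k\ge 1$, the groups in the conjecture are not of type~$\mathrm{FP}_{4g-5-k}$.

As applications, we compute the dimension of the corresponding groups for surfaces with punctures and boundary, and we bound the first Betti number of surface bundles with injective monodromy.
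\end{abstract}
\maketitle

\section{Introduction}

\subsection{Fixing a subspace of homology}

Let $S$ be a closed connected oriented surface of genus~$g$, with mapping class group~$\Mod(S)$. We write $H:=\h_1(S;\RR)$ and denote the intersection form by~$\langle\cdot,\cdot\rangle$. A subspace $V\sub H$ is \textbf{rational} if it is spanned by integral classes. Its \textbf{genus} is half the rank of the restriction of the intersection form to~$V$, and $V$~is \textbf{symplectic} if this restriction is non-degenerate. The \textbf{partial Torelli group} of~$V$ is
\[\I(S,V):=\{f\in\Mod(S) \mid f_*v=v \text{ for all } v\in V\}.\]
When $V$ is spanned by the first $k$~pairs of a symplectic basis of $\h_1(S;\ZZ)$, this group is denoted by~$\I^k(S)$. So $\I^0(S)$ is the whole mapping class group, and $\I^g(S)$ is the Torelli group.

For $g\ge 2$, the virtual cohomological dimension is known at both ends of this family. It equals $4g-5$ for $k=0$ by a theorem of Harer \cite{Ha86}, and $3g-5$ for $k=g$ by a theorem of Bestvina, Bux and Margalit \cite[Theorem~A]{BBM10}. The latter authors conjectured that $\vcd\I^k(S)=4g-5-k$ for all $0\le k\le g$ \cite[Conjecture~1.2]{BBM10}. Our first main theorem proves their conjecture, and allows~$V$ to be degenerate.

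\begin{thm}[Dimension of partial Torelli groups]\label{thm:main}
Let $S$ be a closed connected oriented surface of genus $g\ge2$, and let $V\sub \h_1(S;\RR)$ be a rational subspace of genus~$k$. Then
\[\vcd\I(S,V)=4g-5-k.\]
\end{thm}

The theorem appears again, with its proof, as Theorem~\ref{thm.dim}. The new part is the upper bound. The lower bound comes from a construction of Mess \cite{Me90}.

\subsection{Forgetting invisible curves}

We start from the device that Herrmann and Quintanilha use to study hypersurfaces in a fixed homology class~$x$ \cite[Sections 3~and~4]{HQ20}. The oriented surgery of two representatives of~$x$ represents~$2x$. It decomposes into two representatives of~$x$, and one of these carries at most half of the total complexity. If complexity means hyperbolic length, it follows that the shortest representatives of~$x$ never cross. Taking $x\in V$, we obtain an equivariant map from Teichm\"uller space to the space of weighted multicurves representing~$x$.

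One would like to bound the dimension of~$\I(S,V)$ by the largest value of
\begin{center}
(dimension of a cell) $+$ (cohomological dimension of its stabilizer)
\end{center}
on that space. This is how the Torelli group is treated in \cite{BBM10}. For smaller~$V$ the estimate is too weak, because the Dehn twist about every curve orthogonal to~$V$ belongs to the group. We call such curves invisible. For $k=1$ there are pants decompositions carrying~$x$ in which all but two curves are invisible, and for them the sum is at least $(2g-3)+(3g-5)=5g-8$.

Our remedy is to erase the invisible curves. We have no control over the homotopy type of the resulting space, but none is needed: the estimate is valid for any space that receives an equivariant map from a contractible one. Erasing curves gives the remaining weights additional freedom. The core of the proof is an inequality (Lemma~\ref{lem.count}) showing that this freedom is paid for by the linear conditions that fixing~$V$ imposes on multitwists.

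The estimate is attained at the stabilizer of a single curve. A closer look at that stabilizer gives our second main theorem, proved below as Theorem~\ref{thm.notFP}.

\begin{thm}[Failure of finiteness in the top dimension]\label{thm:main2}
If $g\ge 2$ and $1\le k\le g$, then $\I^k(S)$ is not of type $\mathrm{FP}_{4g-5-k}$. In particular, none of its finite-index subgroups has a finite classifying space.
\end{thm}

\subsection{Other results on dimension}

Three cases of the conjecture were available before. Besides $k=0$ and $k=g$, the case $k=g-1$ follows from the extension
\[1\to \I^g(S)\to \I^k(S)\to \Sp_{2(g-k)}(\ZZ)\to 1.\]
For $1\le k\le g-2$, this extension and Harer's theorem give only
\[\vcd \I^k(S)\le\min\{4g-5,\ 3g-5+(g-k)^2\},\]
and we know of no better published bound. For $k=g$, Theorem~\ref{thm:main2} follows from the stronger statement that the top homology of the Torelli group is infinitely generated \cite[Theorem~C]{BBM10}, which in genus~$2$ goes back to McCullough--Miller and Mess \cite{MM86,Me92}.

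The closest earlier work is that of Bestvina, Bux and Margalit. They introduced the complex of minimizing cycles and proved it contractible \cite[Theorem~E]{BBM10}; Hatcher and Margalit gave another account \cite{HM12}. Using shortest cycles and estimating stabilizers one multicurve at a time are their ideas. In particular, the non-crossing statement (Proposition~\ref{prop.nocross}) is proved in \cite[Section~3.1]{BBM10}, by a decomposition argument that goes back to Thurston \cite[Lemma~1]{Th86}. We include its short proof. We use neither the contractibility of their complex nor their formula for the Torelli group, so we also recover that formula. We do use Harer's theorem.

Brendle, Childers and Margalit adapted the method of \cite{BBM10} to the hyperelliptic Torelli group \cite{BCM13}. The name ``partial Torelli group'' is due to Putman, who proved homological stability for these groups \cite{Pu23}.

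\subsection{Additional results}

Theorem~\ref{thm:main} determines the dimension of the analogous groups for surfaces with punctures and boundary (Corollary~\ref{cor.boundary}). This includes all of Putman's groups on a surface of genus at least~$2$ with one boundary component. It also limits how much homology a large subgroup of~$\Mod(S)$ can fix:

\begin{thm}[Large groups fix little homology]
If $g\ge 2$, then every subgroup $\Gamma\le\Mod(S)$ satisfies $\vcd\Gamma+\dim H^\Gamma\le 5g-5$.
\end{thm}

This is part of Corollary~\ref{cor.fixed}, where we also record that it is sharp and translate it into a statement about surface bundles.

\subsection{Outline of the article}

Section~\ref{sec.cd} collects what we need about cohomological dimension. Section~\ref{sec.short} contains the oriented surgery argument. In Section~\ref{sec.visible} we define the space of visible cycles and map Teichm\"uller space to it. The dimension formula is proved in Section~\ref{sec.dim}, and the failure of finiteness in Section~\ref{sec.notFP}. The applications are in Section~\ref{sec.appl}.

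\section{A note on cohomological dimension}\label{sec.cd}

Our references are Brown's book \cite{Br82} for group cohomology, and the book of Farb and Margalit \cite{FM12} for surfaces. We use the following standard facts freely.

\begin{enumerate}
\item Cohomological dimension does not increase on passing to a subgroup, and it is subadditive in extensions. A torsion-free group has the same cohomological dimension as its finite-index subgroups \cite[Chapter~VIII]{Br82}.
\item An extension of a duality group by a duality group is a duality group, and the dimensions add. The same holds for Poincar\'e duality groups \cite{BE73}.
\item For a closed surface~$\Sigma$, the mapping classes acting trivially on $\h_1(\Sigma;\ZZ/3)$ form a torsion-free subgroup of finite index in~$\Mod(\Sigma)$.
\item Let $\Sigma$ be closed of genus~$h$, and let $\PMod(\Sigma,m)$ be its pure mapping class group with $m\ge1$ marked points. By the Birman exact sequence, the kernel of $\PMod(\Sigma,m)\to\Mod(\Sigma)$ has cohomological dimension $m+1$ if $h\ge 2$, and $m-1$ if $h=1$. If $h=0$ and $m\ge 3$, then $\cd\PMod(\Sigma,m)=m-3$.
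\end{enumerate}

For a $\Gamma$-space~$K$ and a $\ZZ\Gamma$-module~$A$, we write $\h^*_\Gamma(K;A)$ for the cohomology of the Borel construction with local coefficients in~$A$. The next lemma is a variant of Quillen's estimate \cite[Proposition~11]{Se71}, in which $K$~need not be contractible.

\begin{lem}[Dimension bound from an equivariant map]\label{lem.criterion}
Let $K$ be a $\Gamma$-space with a finite invariant filtration $\emptyset=K^0\sub K^1\sub\dots\sub K^r=K$. Suppose that each~$K^j$ is obtained from~$K^{j-1}$ by equivariantly attaching a family of CW-complexes~$K_M$ along subcomplexes~$\bd K_M$, where $M$~ranges over a $\Gamma$-set. Suppose also that the stabilizers satisfy
\[\cd\Gamma_M+\dim K_M\le n\]
whenever $K_M\neq\emptyset$. Then:
\begin{enumerate}
\item $\h^i_\Gamma(K,K^j;A)=0$ for all $i>n$, all~$j$ and all~$A$;
\item if some contractible $\Gamma$-space maps equivariantly to~$K$, then $\cd\Gamma\le n$.
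\end{enumerate}
\end{lem}

\begin{proof}
By excision, $\h^i_\Gamma(K^j,K^{j-1};A)$ is the product of the groups $\h^i_{\Gamma_M}(K_M,\bd K_M;A)$, with one factor for each orbit of indices. Each factor is computed by a spectral sequence with
\[E_2^{p,q}=\h^p\bigl(\Gamma_M;\h^q(K_M,\bd K_M;A)\bigr),\]
and these terms vanish for $p+q>n$. The long exact sequences of triples now give~(1).

If $E\to K$ is equivariant and $E$ is contractible, then the composite
\[\h^i(\Gamma;A)\to \h^i_\Gamma(K;A)\to \h^i_\Gamma(E;A)\]
is an isomorphism. The middle group vanishes for $i>n$, which gives~(2).
\end{proof}

\section{Shortest cycles do not cross}\label{sec.short}

From now on $S$ has genus $g\ge 2$. A \textbf{curve} is an isotopy class of essential simple closed curves in~$S$, and a \textbf{multicurve} is a set of distinct curves that have disjoint representatives.

\begin{dfn}
For a multicurve~$M$, let $\RR^M$ be the vector space spanned by the oriented curves of~$M$, where reversing the orientation of a curve changes its sign. A \textbf{cycle} is an element $z=\sum_c z_c\,c$ of some~$\RR^M$. We regard $\RR^{M'}$ as a subspace of~$\RR^M$ whenever $M'\sub M$.

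The \textbf{support} of~$z$ is the set of curves with $z_c\ne0$, and $z$~is \textbf{integral} if all~$z_c$ are integers. We write $[z]\in H$ for the class that $z$ represents.
\end{dfn}

Every closed oriented $1$-submanifold of~$S$ determines an integral cycle in the same homology class: discard the inessential components and add up the others.

Let $\T$ be the Teichm\"uller space of~$S$. For $X\in\T$, the length of a cycle is $\ell_X(z):=\sum_c|z_c|\,\ell_X(c)$, where $\ell_X(c)$ is the length of the geodesic representing~$c$. Only finitely many integral cycles have length below any given bound.

Fix a non-zero class $x\in \h_1(S;\ZZ)$. We denote by $\Min(X)$ the set of integral cycles of least length among those representing~$x$. It is finite and non-empty.

\begin{prop}[Compatibility of shortest cycles]\label{prop.nocross}
For every $X\in \T$:
\begin{enumerate}
\item the union of the supports of the cycles in~$\Min(X)$ is a multicurve;
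\item $X$ has a neighborhood~$U_X$ such that $\Min(Y)\sub\Min(X)$ for all $Y\in U_X$.
\end{enumerate}
\end{prop}

The first part rests on the decomposition step from \cite[Section~3]{HQ20}.

\begin{lem}[Decomposing a representative of $2x$]\label{lem.halve}
Every closed oriented $1$-submanifold $C\subset S$ representing~$2x$ is a disjoint union $T_0\sqcup T_1$ of two submanifolds representing~$x$.
\end{lem}

\begin{proof}
Every loop transverse to~$C$ crosses it an even number of times. So we can label the components of $S\setminus C$ by $0$ and~$1$, in such a way that the label changes across each component of~$C$. Let $T_i$ be the union of the components of~$C$ with the label~$i$ on their left. Then $T_0-T_1$ is the oriented boundary of the union of the regions labeled~$0$. Hence $[T_0]=[T_1]$, and these two classes add up to~$2x$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.nocross}]
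(1) Let $z_0,z_1\in\Min(X)$ have length~$\ell$, and suppose that a geodesic in the support of~$z_0$ crosses one in the support of~$z_1$. Let $G$ be the union of all geodesics in the two supports.

Represent each~$z_i$ by an oriented submanifold~$C_i$ consisting of parallel copies of its geodesics, inside a thin regular neighborhood of~$G$. We arrange that $C_0$ and~$C_1$ are transverse and meet only near the crossing points of~$G$. Now perform oriented surgery, that is, resolve every point of $C_0\cap C_1$ in the way that respects the orientations. The result is an embedded submanifold~$C$ representing~$2x$.

Collapsing the neighborhood onto~$G$ turns the components of~$C$ into closed piecewise geodesic paths of total length~$2\ell$, which together cover~$G$. At least one of these paths has a corner. Otherwise they would all be geodesics, and two of them would cross, although they are homotopic to disjoint curves. A path with a corner can be shortened within its homotopy class. So the geodesics homotopic to the essential components of~$C$ have total length less than~$2\ell$.

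Write $C=T_0\sqcup T_1$ as in Lemma~\ref{lem.halve}. The integral cycles determined by $T_0$ and~$T_1$ both represent~$x$, and their lengths add up to less than~$2\ell$. One of them is therefore shorter than~$\ell$, which is a contradiction.

(2) There is $\kappa>1$ such that every integral cycle that represents~$x$ and is not in~$\Min(X)$ has $X$-length greater than~$\kappa^2\ell$. For $Y$ close to~$X$, the metrics can be chosen $\kappa$-bi-Lipschitz to each other. Such a cycle then has $Y$-length greater than~$\kappa\ell$, while the cycles in $\Min(X)$ have $Y$-length at most~$\kappa\ell$.
\end{proof}

\section{The space of visible cycles}\label{sec.visible}

In this section we fix a rational \emph{symplectic} subspace $V\sub H$ of genus $k\ge1$, and a non-zero integral class $x\in V$. Let $\pi\colon H=V\oplus V^\perp\to V$ be the projection. Let $\Gamma$ be the group of elements of~$\I(S,V)$ that act trivially on $\h_1(S;\ZZ/3)$. It is torsion-free and has finite index in~$\I(S,V)$.

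\begin{dfn}
A curve~$c$ is \textbf{visible} if $\pi[c]\neq 0$, and \textbf{invisible} otherwise. A multicurve is visible (or invisible) if all of its curves are. The \textbf{visible part} of a cycle is obtained by deleting the terms that belong to invisible curves.
\end{dfn}

Cutting~$S$ along a multicurve~$M$ produces compact connected surfaces, which we call the \textbf{pieces} of~$M$. For a piece~$R$, let $H_R\sub H$ be the image of $\h_1(R;\RR)$.

If $z$ represents~$x$ and has visible part~$m$, then $x-[m]$ is carried by invisible curves in the pieces of the support of~$m$. The following definition retains only linear information about these curves.

\begin{dfn}\label{dfn.K}
Let $M$ be a visible multicurve. A subspace $E_R\sub H$ is \textbf{admissible} for a piece~$R$ of~$M$ if either
\begin{itemize}
\item $R$ has positive genus and $E_R=H_R\cap V^\perp$, or
\item $R$ has genus~$0$ and $E_R$ is spanned by the classes of a (possibly empty) invisible multicurve contained in~$R$.
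\end{itemize}
We define
\[K_M:=\Bigl\{m\in\RR^M \Bigm| x-[m]\in \textstyle\sum_R E_R \text{ for some choice of admissible } E_R\Bigr\}.\]
The \textbf{space of visible cycles}~$K$ is the union of all the~$K_M$.
\end{dfn}

The simple closed curves in a planar surface represent only finitely many homology classes. Hence $K_M$~is a finite union of affine subspaces of~$\RR^M$. The set $K_\emptyset$ is empty, since $x\notin V^\perp$.

\begin{lem}[Passing to a smaller support]\label{lem.faces}
If $M'\sub M$ are visible multicurves, then $K_M\cap\RR^{M'}\sub K_{M'}$.
\end{lem}

\begin{proof}
Choose admissible subspaces~$E_R$ for the pieces of~$M$, and let $R'$ be a piece of~$M'$. It suffices to show that $\sum_{R\sub R'}E_R$ lies in a subspace that is admissible for~$R'$. If $R'$ has positive genus, this is clear. If $R'$ has genus~$0$, then so does every piece $R\sub R'$, and the invisible multicurves spanning these~$E_R$ together form an invisible multicurve in~$R'$.
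\end{proof}

We give~$K$ the weak topology with respect to the subsets~$K_M$. Let $K^j\sub K$ consist of the cycles whose support has at most $j$~curves, so that $K^0=\emptyset$ and $K^{3g-3}=K$. Let $\bd K_M\sub K_M$ consist of the cycles whose support is not all of~$M$. Then $(K_M,\bd K_M)$ is a polyhedral pair. By Lemma~\ref{lem.faces}, the space~$K^j$ is obtained from~$K^{j-1}$ by attaching the~$K_M$ with $|M|=j$ along the~$\bd K_M$. The group~$\Gamma$ fixes $x$ and preserves~$V^\perp$, so it acts on~$K$ compatibly with this structure.

\begin{prop}[Mapping Teichm\"uller space to $K$]\label{prop.map}
There is a continuous $\Gamma$-equivariant map $f\colon\T\to K$.
\end{prop}

\begin{proof}
The group~$\Gamma$ acts freely and properly discontinuously on~$\T$. By lifting a sufficiently fine triangulation of the smooth manifold~$\T/\Gamma$, we obtain an invariant triangulation of~$\T$ in which every simplex lies in a neighborhood~$U_X$ as in Proposition~\ref{prop.nocross}. For each vertex~$v$ choose a cycle $z_v\in\Min(v)$, equivariantly.

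If $v_0,\dots,v_r$ span a simplex, then $z_{v_0},\dots,z_{v_r}$ all lie in one set~$\Min(X)$, so they are supported on a common multicurve. Thus each convex combination $\sum t_iz_{v_i}$ is a cycle representing~$x$. We define $f(\sum t_iv_i)$ to be its visible part. This lies in~$K_M$, where $M$~is its support.

On each simplex, $f$~is an affine map into a finite-dimensional space of cycles, and its image is covered by finitely many of the closed sets~$K_M$. Hence $f$~is continuous.
\end{proof}

\section[The dimension formula]{The group $\I(S,V)$ has dimension $4g-5-k$}\label{sec.dim}

This section is devoted to the first main theorem.

\begin{thm}[Dimension of partial Torelli groups]\label{thm.dim}
Let $S$ be a closed connected oriented surface of genus $g\ge2$, and let $V\sub \h_1(S;\RR)$ be a rational subspace of genus~$k$. Then $\vcd\I(S,V)=4g-5-k$.
\end{thm}

The upper bound is proved by induction on~$g$, and the inductive step is the next proposition. Until the end of its proof we keep the data $V$, $x$, $\pi$ and~$\Gamma$ of Section~\ref{sec.visible}.

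\begin{prop}[Estimate at a visible multicurve]\label{prop.estimate}
Assume that the upper bound in Theorem~\ref{thm.dim} holds for all surfaces of genus~$h$ with $2\le h<g$. Then every visible multicurve~$M$ with $K_M\neq\emptyset$ satisfies
\[\cd\Gamma_M+\dim K_M\le 4g-5-k.\]
\end{prop}

Fix such an~$M$; it is non-empty. Let $L\sub H$ be the span of the classes of its curves. We attach the following numbers to~$M$:
\begin{itemize}
\item $N$ is the number of pieces, and $Z$ is the number of pieces of genus~$0$;
\item $D:=\dim L$ and $s:=\dim\pi(L)$;
\item $\tau$ is the dimension of the subspace $\Theta\sub V\otimes L$ spanned by the tensors $\pi[c]\otimes[c]$ with $c\in M$. These tensors do not depend on the orientation of~$c$.
\end{itemize}

For a piece~$R$, let $g_R$ be its genus and $n_R$ its number of boundary components. Let $W_R\sub L$ be the span of the classes of these components, and let $\hat R$ be the closed surface obtained by capping them off. Put $z_R:=1$ if $g_R=0$, and $z_R:=0$ otherwise. Finally, set
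\[e_R:=\begin{cases}\dim(W_R\cap V^\perp)&\text{if } g_R>0,\\ \min\{\dim(W_R\cap V^\perp),\ n_R-3\}&\text{if } g_R=0.\end{cases}\]

The relations among the classes of the curves of~$M$ are generated by the boundaries of the pieces, so $D$~is the first Betti number of the dual graph of~$M$. Therefore
\begin{equation}\label{eq.euler}
|M|=D+N-1,\qquad \sum_R g_R=g-D,\qquad \sum_R(n_R-2)=2D-2.
\end{equation}
We will also use the standard orthogonal decomposition
\begin{equation}\label{eq.split}
L^\perp/L=\bigoplus_R H_R/W_R\cong\bigoplus_R \h_1(\hat R;\RR).
\end{equation}

The proof of Proposition~\ref{prop.estimate} consists of three lemmas. The first two bound the two summands separately.

\begin{lem}[Dimension of $K_M$]\label{lem.cell}
We have $\dim K_M\le N-1+\sum_R e_R$.
\end{lem}

\begin{proof}
Fix admissible subspaces~$E_R$. The affine subspace of~$\RR^M$ that they define is either empty or a translate of the pre-image of $L\cap\sum_RE_R$ under the surjection $\RR^M\to L$. The kernel of this surjection has dimension $N-1$.

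By~\eqref{eq.split}, a sum of elements $v_R\in H_R$ lies in~$L$ only if each~$v_R$ lies in~$W_R$. Hence
\[L\cap\sum_RE_R=\sum_R(E_R\cap W_R).\]
Each $E_R\cap W_R$ is contained in $W_R\cap V^\perp$. If $R$ has genus~$0$, then $E_R$ is spanned by disjoint invisible curves in~$R$. None of them is parallel to the boundary of~$R$, which is visible, so there are at most $n_R-3$ of them. In either case $\dim(E_R\cap W_R)\le e_R$.
\end{proof}

\begin{lem}[Dimension of the stabilizer]\label{lem.stab}
Under the assumption of Proposition~\ref{prop.estimate},
\[\cd\Gamma_M\le 4g-3-k-N-D-\tau+Z+s.\]
\end{lem}

\begin{proof}
Let $\Gamma'\le\Gamma_M$ be the finite-index subgroup that preserves each curve of~$M$ together with its orientation. Cutting along~$M$ and capping with marked discs gives a homomorphism
\[\Gamma'\to\prod_R\PMod(\hat R,n_R),\]
whose kernel lies in the free abelian group generated by the Dehn twists~$T_c$ with $c\in M$ \cite[Section~3.6]{FM12}.

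We first bound the kernel. Up to a sign convention, the multitwist $\prod_c T_c^{m_c}$ acts on homology by
\[v\mapsto v+\sum_c m_c\langle v,[c]\rangle[c].\]
For $v\in V$ we have $\langle v,[c]\rangle=\langle v,\pi[c]\rangle$, and the form is non-degenerate on~$V$. So the multitwist fixes~$V$ pointwise exactly when $\sum_c m_c\,\pi[c]\otimes[c]=0$. The kernel therefore has rank at most $|M|-\tau$.

Next we bound the image. The subspace $V\cap L^\perp$ is the orthogonal complement of~$\pi(L)$ in~$V$. It has codimension~$s$ in~$V$, and hence genus at least $k-s$. Let $V_R\sub \h_1(\hat R;\RR)$ be its projection to the summand of~\eqref{eq.split} indexed by~$R$. This is a rational subspace, whose genus we call~$k_R$. The form on $V\cap L^\perp$ is pulled back from the orthogonal sum of the~$V_R$, so
\[\sum_R k_R\ge k-s.\]
The group~$\Gamma'$ preserves each summand of~\eqref{eq.split} and fixes $V\cap L^\perp$ pointwise. It therefore fixes each~$V_R$ pointwise.

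So the image of~$\Gamma'$ in $\PMod(\hat R,n_R)$ lies in the pre-image of $\I(\hat R,V_R)$. We claim that this pre-image has virtual cohomological dimension at most
\[4g_R-4+n_R+z_R-k_R.\]
Note that $g_R<g$, because $D\ge1$. If $g_R\ge2$, our assumption and the Birman exact sequence give the bound $(4g_R-5-k_R)+(n_R+1)$. If $g_R=1$, then $\I(\hat R,V_R)$ is a subgroup of~$\SL_2(\ZZ)$, and it is trivial when $k_R=1$; this gives the bound $(1-k_R)+(n_R-1)$. If $g_R=0$, the bound is $n_R-3$. All three agree with the claim.

Adding up the contributions and using~\eqref{eq.euler}, we obtain
\begin{align*}
\cd\Gamma_M&\le (|M|-\tau)+4(g-D)-4N+2|M|+Z-(k-s)\\
&=4g-3-k-N-D-\tau+Z+s.\qedhere
\end{align*}
\end{proof}

The third lemma compares the error terms in the first two. It relies on every curve of~$M$ being visible.

\begin{lem}[Counting conditions on multitwists]\label{lem.count}
We have
\[Z+s+\sum_Re_R\le D+\tau-1.\]
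\end{lem}

\begin{proof}
Order the pieces as $R_1,\dots,R_N$, in such a way that each piece after the first shares a curve of~$M$ with an earlier one. We abbreviate $W_{R_i},n_{R_i},e_{R_i},z_{R_i}$ to $W_i,n_i,e_i,z_i$. Pick a boundary curve~$c_0$ of~$R_1$, and define
\[U_0:=\RR\,\pi[c_0],\qquad U_i:=U_{i-1}+\pi(W_i),\qquad t_i:=\dim U_i-\dim U_{i-1}.\]
Then $U_N=\pi(L)$, and so $\sum_i t_i=s-1$.

By the choice of the ordering, each~$R_i$ has a boundary component whose class projects to a non-zero vector of~$U_{i-1}$. Hence $\dim\pi(W_i)\ge t_i+1$, and
\begin{equation}\label{eq.local}
e_i+t_i\le\dim W_i-1.
\end{equation}

Orient the boundary components of~$R_i$ as the boundary of~$R_i$. Their classes add up to zero, so $\dim W_i\le n_i-1$. Call the index~$i$ \textbf{special} if $t_i\ge1$ and $\dim W_i=n_i-1$. Then
\begin{equation}\label{eq.cases}
e_i+t_i+z_i\le\begin{cases}n_i-1&\text{if $i$ is special,}\\ n_i-2&\text{otherwise.}\end{cases}
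\end{equation}
Indeed, this follows from~\eqref{eq.local} if $i$~is special, if $z_i=0$, or if $\dim W_i\le n_i-2$. In the only remaining case we have $z_i=1$ and $t_i=0$, and it follows from $e_i\le n_i-3$.

\begin{claim}
There are at most $\tau-D$ special indices.
\end{claim}

Granting the claim, we sum~\eqref{eq.cases} over~$i$ and use~\eqref{eq.euler} to obtain
\[\sum_ie_i+(s-1)+Z\le(2D-2)+(\tau-D),\]
which is the inequality of the lemma.

To prove the claim, choose a linear form $\lambda\colon V\to\RR$ that is non-zero on $\pi[c]$ for every $c\in M$. This is possible because $M$~is visible. The map $\lambda\otimes\mathrm{id}\colon\Theta\to L$ is then surjective, so its kernel has dimension $\tau-D$. For each~$i$, consider the sum over the oriented boundary components of~$R_i$
\[\theta_i:=\sum_{c\,\sub\,\bd R_i}\frac{\pi[c]\otimes[c]}{\lambda(\pi[c])}\ \in\ \Theta\cap(U_i\otimes L).\]
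Its image under $\lambda\otimes\mathrm{id}$ is $[\bd R_i]=0$. So it suffices to show that the~$\theta_i$ with special~$i$ are linearly independent. This will follow once we know that $\theta_i\notin U_{i-1}\otimes L$ for special~$i$.

Suppose instead that $i$ is special and $\theta_i\in U_{i-1}\otimes L$. Since $t_i\ge1$, there is a linear form $\mu\colon V\to\RR$ that vanishes on~$U_{i-1}$ but not on~$\pi(W_i)$. Applying $\mu\otimes\mathrm{id}$ to~$\theta_i$ gives
\[\sum_{c\,\sub\,\bd R_i}\frac{\mu(\pi[c])}{\lambda(\pi[c])}\,[c]=0.\]
As $\dim W_i=n_i-1$, every linear relation among the boundary classes of~$R_i$ has all its coefficients equal. But one boundary class projects into~$U_{i-1}$, so one of the coefficients above is zero. Hence they all are, and $\mu$~vanishes on~$\pi(W_i)$. This contradiction proves the claim.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop.estimate}]
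By Lemmas \ref{lem.cell} and~\ref{lem.stab},
\[\cd\Gamma_M+\dim K_M\le 4g-4-k+\Bigl(Z+s+\sum_Re_R-D-\tau\Bigr).\]
By Lemma~\ref{lem.count}, the expression in parentheses is at most~$-1$.
\end{proof}

For the lower bound we use the subgroups constructed by Mess \cite{Me90}, which are also described in \cite{BBM10}.

\begin{prop}[Mess subgroups]\label{prop.mess}
For every rational subspace $V\sub H$ of genus~$k$, the group $\I(S,V)$ contains a Poincar\'e duality group of dimension $4g-5-k$.
\end{prop}

\begin{proof}
Let $r:=\dim(V\cap V^\perp)$. The form on~$V^\perp$ has an $r$-dimensional radical and rank $2(g-k-r)$, so $V^\perp$ contains a rational isotropic subspace of dimension $g-k$. A basis of its integral points extends to a symplectic basis of $\h_1(S;\ZZ)$, and every symplectic basis can be realized geometrically. We thus find disjoint one-holed tori in~$S$, containing non-separating curves $a_1,\dots,a_g$, such that $[a_i]\in V^\perp$ for $i\le g-k$.

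Choose nested subsurfaces $S_1\subset\dots\subset S_{g-1}$, where $S_j$ has genus~$j$, has one boundary component, and contains the first $j$~tori. Let $\hat S_j$ be the closed surface obtained by capping off~$S_j$, and put $\hat S_g:=S$. For $2\le j\le g$ we construct a Poincar\'e duality group $B_j\le\Mod(\hat S_j)$ of dimension
\[3j-5+\min\{j,g-k\}.\]

Let $B_2$ be the free abelian group generated by the twist about~$\bd S_1$ and the twists $T_{a_i}$ with $i\le\min\{2,g-k\}$. Given~$B_j$ with $j<g$, let $B_j'$ be its pre-image in~$\Mod(S_j)$. The kernel of $B_j'\to B_j$ is the fundamental group of the unit tangent bundle of~$\hat S_j$, so $B_j'$~is a Poincar\'e duality group whose dimension is larger by~$3$. The inclusion $S_j\subset\hat S_{j+1}$ embeds $B_j'\times\langle T_{a_{j+1}}\rangle$ in $\Mod(\hat S_{j+1})$. Let $B_{j+1}$ be this product if $j+1\le g-k$, and let it be~$B_j'$ otherwise.

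The image of~$B_g$ in the symplectic group is generated by the transvections along $[a_1],\dots,[a_{g-k}]$. These fix~$V$ pointwise, so $B_g\le\I(S,V)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.dim}]
Proposition~\ref{prop.mess} gives the lower bound. We prove the upper bound by induction on~$g$; for $g=2$ the assumption of Proposition~\ref{prop.estimate} is vacuous.

If $k=0$, the bound follows from Harer's theorem that $\vcd\Mod(S)=4g-5$ \cite{Ha86}. If $k\ge1$, then $V$~contains a rational symplectic subspace of genus~$k$. Replacing~$V$ by it only enlarges the group, so we may assume that we are in the setting of Section~\ref{sec.visible}. By Proposition~\ref{prop.estimate}, the space~$K$ satisfies the hypotheses of Lemma~\ref{lem.criterion} with $n=4g-5-k$. By Proposition~\ref{prop.map}, the contractible space~$\T$ maps equivariantly to~$K$. Hence $\cd\Gamma\le 4g-5-k$.
\end{proof}

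\section[Failure of finiteness]{The group $\I^k(S)$ is not of type $\mathrm{FP}_{4g-5-k}$}\label{sec.notFP}

Recall that a group is of \textbf{type $\mathrm{FP}_n$} if the trivial module~$\ZZ$ has a projective resolution that is finitely generated in degrees up to~$n$. This property passes to finite-index subgroups.

\begin{thm}[Failure of finiteness in the top dimension]\label{thm.notFP}
If $g\ge 2$ and $1\le k\le g$, then $\I^k(S)$ is not of type $\mathrm{FP}_{4g-5-k}$.
\end{thm}

As in the proof of \cite[Theorem~C]{BBM10}, we reduce to the stabilizer of a curve. Fix a geometric symplectic basis $a_1,b_1,\dots,a_g,b_g$, and let $V$ be spanned by the classes of the first $k$~pairs. Put
\[a:=a_1,\qquad x:=[a_1],\qquad y:=[b_1],\qquad n:=4g-5-k.\]
Let $\Gamma$ and~$K$ be as in Section~\ref{sec.visible}, and let $G\le\Gamma$ be the stabilizer of~$a$.

\begin{lem}[Restricting to a curve stabilizer]\label{lem.res1}
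For every $\ZZ\Gamma$-module~$A$, the restriction $\h^n(\Gamma;A)\to \h^n(G;A)$ is surjective.
\end{lem}

\begin{proof}
The space~$K^1$ is discrete, and the cycle~$a$ is a point of it with stabilizer~$G$. By Lemma~\ref{lem.criterion}(1), restriction to this point gives a surjection $\h^n_\Gamma(K;A)\to \h^n(G;A)$. We show that it factors through the map in the statement.

For small $\varepsilon>0$, let $F\subset\T$ be the set of metrics in which $a$~has length~$\varepsilon$ and all other curves have length at least~$2\varepsilon$. It is $G$-invariant, and its $\Gamma$-translates form a locally finite family of disjoint closed sets. It is also contractible: by the collar lemma, Fenchel--Nielsen coordinates identify it with the product of a line and the thick part of the Teichm\"uller space of the surface cut along~$a$ (see \cite[Section~5]{Iv02}).

On a neighborhood of~$F$ we have $\Min(X)=\{a\}$. If the triangulation in Proposition~\ref{prop.map} is fine enough, then $f$~therefore sends all of~$F$ to the point~$a$. So the surjection above is the composite
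\[\h^n_\Gamma(K;A)\xrightarrow{f^*}\h^n_\Gamma(\T;A)\to \h^n_G(F;A),\]
whose second arrow is the restriction from~$\Gamma$ to~$G$.
\end{proof}

Let $\Delta$ be the set of isotopy classes of one-holed tori in~$S$ that contain~$a$.

\begin{lem}[Restricting to torus stabilizers]\label{lem.res2}
For every $\ZZ G$-module~$A$, the restriction
\[\h^n(G;A)\to\prod_{\delta}\h^n(G_\delta;A)\]
is surjective, where $\delta$ ranges over representatives of the $G$-orbits in~$\Delta$.
\end{lem}

\begin{proof}
Let $J$ be the kernel of the augmentation $\ZZ[\Delta]\to\ZZ$. By the long exact sequence and Shapiro's lemma, it suffices to show that $\Ext^n_G(J,A)=0$.

Cut~$S$ along~$a$ and cap off with marked discs. This gives a closed surface~$\Sigma$ of genus $g-1$ with two marked points~$p,q$, and identifies~$\Delta$ with the set of isotopy classes of embedded arcs from~$p$ to~$q$. No non-trivial power of~$T_a$ fixes~$y$, so $G$~embeds in $\PMod(\Sigma,2)$. Let $P$ be the kernel of $\PMod(\Sigma,2)\to\Mod(\Sigma)$, and put $G_0:=G\cap P$.

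The group~$P$ is the fundamental group of a compact aspherical $d$-manifold~$Y$ whose boundary is connected, aspherical and $\pi_1$-injective. If $g\ge3$, then $d=4$, and $Y$ is the complement of an open tubular neighborhood of the diagonal in $\Sigma\times\Sigma$. If $g=2$, then $d=2$, and $Y$ is a one-holed torus. In both cases $P$~acts transitively on~$\Delta$ with stabilizer $\pi_1(\bd Y)$. Hence, for the cover $Y_0\to Y$ corresponding to~$G_0$,
\[\Ext^{i-1}_{G_0}(J,A)\cong \h^i(Y_0,\bd Y_0;A).\]

The curve~$b_1$ becomes an arc joining $p$ to~$q$. Its class in $\h_1(\Sigma,\{p,q\};\ZZ)$ is fixed by~$G$, whereas pushing~$p$ around a loop changes it by the class of that loop. So $G_0$ has infinite index in~$P$, and $Y_0$ is connected and non-compact. By Poincar\'e duality, $\h^d(Y_0,\bd Y_0;A)$ is the locally finite homology of~$Y_0$ in degree~$0$, which vanishes. Thus $\Ext^i_{G_0}(J,A)=0$ for $i>d-2$.

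The quotient~$G/G_0$ is a subgroup of~$\Mod(\Sigma)$. It acts trivially on $\h_1(\Sigma;\ZZ/3)$, and it fixes a subspace of genus $k-1$. Therefore $\cd(G/G_0)\le n-d+1$; this is Theorem~\ref{thm.dim} if $g\ge 3$, and is clear for subgroups of $\SL_2(\ZZ)$ if $g=2$. The Lyndon--Hochschild--Serre spectral sequence now shows that $\Ext^i_G(J,A)=0$ for $i>n-1$.
\end{proof}

\begin{lem}[Infinitely many large stabilizers]\label{lem.many}
The group~$G$ has infinitely many orbits in~$\Delta$, and $\cd G_\delta=n$ for every $\delta\in\Delta$.
\end{lem}

\begin{proof}
Let $S_\delta$ be the closure of the complement of the torus~$\delta$, and consider the orthogonal projection of $\h_1(S;\ZZ)$ to $\h_1(S_\delta;\ZZ)$. The divisibility of the image of~$y$ is constant on each $G$-orbit. For every integer $j\ge1$ there is a torus $\delta\in\Delta$ whose homology is spanned by $x$ and $y+j[a_2]$, and for it this divisibility is~$j$. So there are infinitely many orbits.

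Let $V_\delta$ be the image of~$V$ in $\h_1(S_\delta;\RR)$. Since $x$ maps to zero, $V_\delta$ has dimension at most $2k-1$, and hence genus at most $k-1$. The mapping classes of~$S_\delta$ that fix~$V_\delta$ pointwise form a subgroup of~$\I^k(S)$, and a finite-index subgroup of it lies in~$G_\delta$.

If $g\ge3$, apply Proposition~\ref{prop.mess} to the capped-off surface, and take the pre-image in~$\Mod(S_\delta)$. This is a Poincar\'e duality group of dimension at least
\[4(g-1)-5-(k-1)+3=n.\]
If $g=2$, take the group generated by the twist about~$\bd S_\delta$ and, when $k=1$, the twist about a non-separating curve in~$S_\delta$ orthogonal to~$V_\delta$. It is free abelian of rank $3-k=n$. In both cases $n\le\cd G_\delta\le\cd\Gamma=n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.notFP}]
By Lemma~\ref{lem.many}, there are tori $\delta_1,\delta_2,\dots$ in distinct $G$-orbits, and $\ZZ G_{\delta_i}$-modules with non-zero cohomology in degree~$n$. Inducing these modules up to~$\Gamma$ gives $\ZZ\Gamma$-modules~$A_i$ with $\h^n(G_{\delta_i};A_i)\ne0$, since the original module is a direct summand of~$A_i$ over~$G_{\delta_i}$.

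Put $A:=\bigoplus_iA_i$. By Lemmas \ref{lem.res1} and~\ref{lem.res2}, some class in $\h^n(\Gamma;A)$ has non-zero image in $\h^n(G_{\delta_i};A_i)$ for every~$i$. If $\Gamma$ were of type~$\mathrm{FP}_n$, this class would be represented by a homomorphism from a finitely generated module to~$A$. Its image would lie in finitely many summands, which is a contradiction. So neither~$\Gamma$ nor~$\I^k(S)$ is of type~$\mathrm{FP}_n$.
\end{proof}

We do not determine the smallest~$n$ for which $\I^k(S)$ fails to be of type~$\mathrm{FP}_n$.

\section{Boundary components and surface bundles}\label{sec.appl}

We end with two consequences of Theorem~\ref{thm.dim}. Let $S_m^b$ be obtained from~$S$ by removing $m$~points and $b$~open discs. Let $\PMod(S_m^b)$ be its pure mapping class group, with the boundary fixed pointwise. For a rational subspace $V\sub H$, we define $\I(S_m^b,V)$ to be the pre-image of $\I(S,V)$ under the natural surjection $\PMod(S_m^b)\to\Mod(S)$.

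\begin{cor}[Surfaces with punctures and boundary]\label{cor.boundary}
If $g\ge2$, $m+b\ge1$ and $V$~has genus~$k$, then
\[\vcd\I(S_m^b,V)=4g-4+m+2b-k.\]
\end{cor}

\begin{proof}
The kernel of $\PMod(S_m^b)\to\Mod(S)$ is an iterated extension of a closed surface group, $m+b-1$ finitely generated non-trivial free groups, and~$\ZZ^b$. It is thus a duality group of dimension $m+2b+1$. Subadditivity and Theorem~\ref{thm.dim} give the upper bound. The pre-image of the group in Proposition~\ref{prop.mess} is a duality group that attains it.
\end{proof}

Putman's groups \cite{Pu23} are the stabilizers in $\PMod(S_0^1)$ of homomorphisms~$\mu$ from $\h_1(S;\ZZ)$ to finitely generated abelian groups. Such a stabilizer has finite index in $\I(S_0^1,V)$, where $V=(\ker\mu)^\perp$. For $g\ge2$ its virtual cohomological dimension is therefore $4g-2-k$, where $k$~is the genus of~$V$.

\begin{cor}[Invariant homology and surface bundles]\label{cor.fixed}
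Let $g\ge2$.
\begin{enumerate}
\item Every subgroup $\Gamma\le\Mod(S)$ satisfies $\vcd\Gamma+\dim H^\Gamma\le 5g-5$. For each~$n$ with $3g-5\le n\le 4g-5$, equality holds for some subgroup with $\vcd\Gamma=n$.
\item If $E\to B$ is an oriented $S$-bundle with injective monodromy over a closed connected aspherical $n$-manifold, then $b_1(E)\le b_1(B)+5g-5-n$.
\end{enumerate}
\end{cor}

\begin{proof}
(1) The fixed subspace~$H^\Gamma$ is rational; let $k$ be its genus. It contains an isotropic subspace of codimension~$k$, so $\dim H^\Gamma\le g+k$. On the other hand, $\vcd\Gamma\le4g-5-k$ by Theorem~\ref{thm.dim}. The group~$B_g$ from the proof of Proposition~\ref{prop.mess} attains both bounds, since its fixed subspace is the orthogonal complement of $[a_1],\dots,[a_{g-k}]$.

(2) The monodromy group $\Gamma\cong\pi_1(B)$ has cohomological dimension~$n$. The Serre spectral sequence gives $b_1(E)\le b_1(B)+\dim \h^1(S;\RR)^\Gamma$, and $\h^1(S;\RR)\cong H$ equivariantly. Now apply~(1).
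\end{proof}

\end{document}
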